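\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[On the energy-critical beam equation]{On the energy-critical nonlinear beam equation: global well-posedness, scattering and rigidity results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing energy-critical beam equation
$$
u_{tt}+\Delta^2u+mu+|u|^{\frac{8}{N-4}}u=0
$$
on $\R^N$, with $N\geq5$ and $m\geq0$. We prove that every real solution of finite energy is global and scatters, without any assumption of smallness or symmetry. This is the energy-critical endpoint of the Levandosky--Strauss scattering problem. The proof combines Strichartz estimates with a gain of derivatives, a virial identity whose vector field comes from optimal transport, and a Carleman inequality that replaces the missing conservation of mass.
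\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the initial value problem (IVP) for the defocusing nonlinear beam equation, also called the fourth-order wave equation,
\begin{equation}\label{NLB}
\begin{cases}
\partial_t^2u+\Delta^2u+mu+|u|^\alpha u=0,\qquad t\in\R,\ x\in\R^N,\\
(u,\partial_tu)(0)=(u_0,u_1).
\end{cases}
\end{equation}
Here $u$ is real-valued, $m\geq0$ and $\alpha>0$. The equation arises in elasticity and as a model for the interaction of dispersive waves.

We first review what is known. Levandosky \cite{Lev} obtained decay estimates and small data scattering. Levandosky and Strauss \cite{LS} found a Morawetz estimate and conjectured that large solutions scatter too. For $m>0$, Pausader proved the conjecture for $N\geq5$ and $\frac8N<\alpha<\frac8{N-4}$ in \cite{P07}, and for $2\leq N\leq4$ and $\alpha>\frac8N$ in \cite{P10}. For $m=0$, Wang \cite{Wang} studied well-posedness and ill-posedness at low regularity. At the endpoint $\alpha=\frac8{N-4}$ there is a local and small data theory (see \cite{P07,Wang}). To our knowledge, large data global well-posedness and scattering at this endpoint were open in every dimension, even for radial data.

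The corresponding second-order problems are classical. For the wave equation see Grillakis \cite{Gr} and Shatah--Struwe \cite{SS}. For the Schr\"odinger equation see Bourgain \cite{Bo}, Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} and Visan \cite{Vi}. The energy-critical biharmonic Schr\"odinger equation was treated by Pausader \cite{P4a,P4b} and Miao--Xu--Zhao \cite{MXZ}. The proofs for the wave equation rest on finite speed of propagation, and those for the Schr\"odinger equations use the conservation of mass. The beam equation has neither property. It also has no Galilean or Lorentz invariance.

If $u$ solves \eqref{NLB}, then $\lambda^{4/\alpha}u(\lambda^2t,\lambda x)$ solves it with $m\lambda^4$ in place of $m$. The conserved energy
\begin{equation}\label{energy}
E[u]=\int_{\R^N}\Big(\frac12|\partial_tu|^2+\frac12|\Delta u|^2+\frac m2|u|^2+\frac1{\alpha+2}|u|^{\alpha+2}\Big)dx
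\end{equation}
is invariant under this transformation exactly when $\alpha=\frac8{N-4}$. From now on $N\geq5$ and
\begin{equation}\label{exponents}
\alpha=\frac8{N-4},\quad p=\alpha+1,\quad r=\frac{2N}{N-4},\quad q=\frac{2(N+2)}{N-4},\quad a=\frac qp=\frac{2(N+2)}{N+4}.
\end{equation}
The energy space $\mathcal E_m$ is $H^2\times L^2$ if $m>0$ and $\dot H^2\times L^2$ if $m=0$. We write $S(I)=L^q(I\times\R^N)$. A \emph{solution} on an interval $I$ is a function $u$ that satisfies the Duhamel formula, with $(u,\partial_tu)\in C(I;\mathcal E_m)$ and $u\in S(J)$ for every compact $J\subset I$. Our main result is the following.

\begin{theorem}\label{main}
Let $N\geq5$, $m\geq0$ and $\alpha=\frac8{N-4}$. For every $(u_0,u_1)\in\mathcal E_m$, the IVP \eqref{NLB} has a unique global solution $u$, and
$$
\|u\|_{S(\R)}\leq\Lambda(E[u])<\infty,
$$
where the function $\Lambda$ depends only on $N$. Moreover, there are finite energy solutions $u^\pm$ of $\partial_t^2u^\pm+\Delta^2u^\pm+mu^\pm=0$ such that
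$$
\lim_{t\to\pm\infty}\|(u-u^\pm,\partial_tu-\partial_tu^\pm)(t)\|_{\mathcal E_m}=0.
$$
\end{theorem}

Our starting point is the method of Guzm\'an and Pastor \cite{GP} for the inhomogeneous biharmonic Schr\"odinger equation. They use the gain of derivatives in fourth-order Strichartz estimates to keep derivatives off a rough nonlinearity, and they measure solutions in critical norms without derivatives. They then estimate the weighted nonlinearity separately where the weight is large and where it is bounded. For \eqref{NLB} the gain removes all derivatives from the nonlinearity. This gives a Lipschitz stability theory in every dimension, uniformly in $m$. It also lets us cut the nonlinearity sharply and insert weights, which for us are exponential.

The large data argument has three parts. In the first, following Bourgain \cite{Bo} and Kenig--Merle \cite{KM}, we show that a failure of Theorem \ref{main} produces a solution whose orbit is precompact up to a moving center and a varying scale.

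In the second part we show that this solution may be taken to be self-similar, in the sense of Theorem \ref{rigidity} below. We cannot control the motion of the center, so we use a time-independent virial field adapted to the whole trajectory. The idea of testing a conservation law against the gradient of a transport potential comes from Serre's compensated integrability \cite{Se}. To get a Lipschitz field we use a barycentric transport problem, of the kind studied by Gozlan and Juillet \cite{GJ}.

For Schr\"odinger equations, conservation of mass rules out self-similar solutions. In the third part we rule them out by unique continuation. This step does not depend on the sign of the nonlinearity.

\begin{theorem}\label{rigidity}
Let $N\geq5$ and let $u$ be a solution of $\partial_t^2u+\Delta^2u\pm|u|^{\frac8{N-4}}u=0$ on $(0,\infty)$. If the set
$$
\Big\{\big(t^{\frac{N-4}4}u(t,\sqrt t\,\cdot),\ t^{\frac N4}(\partial_tu)(t,\sqrt t\,\cdot)\big):\ t>0\Big\}
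$$
is precompact in $\dot H^2\times L^2$, then $u=0$.
\end{theorem}

The proof uses a Carleman inequality with linear weights, in the spirit of Kenig--Ponce--Vega \cite{KPV} and Ionescu--Kenig \cite{IK} for the Schr\"odinger operator. The beam operator has double characteristics, so we prove a uniform inequality only away from a sphere of tangential frequencies. We therefore use two slopes at once, and the superlinearity of $|u|^\alpha u$ pays for the larger one.

Since we argue by contradiction, we get no explicit bound for $\Lambda$. The second part uses the defocusing sign, and we do not treat scattering for the focusing equation.

Section \ref{prelim} contains the notation and the linear estimates, and Section \ref{local} the local theory. The three parts described above occupy Sections \ref{critical}, \ref{virial} and \ref{selfsimilar}. Theorem \ref{main} is proved in Section \ref{global}.

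\section{Notation and preliminaries}\label{prelim}

We write $A\lesssim B$ if $A\leq cB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The norm of $L^b(\R^N)$ is $\|\cdot\|_b$, the conjugate exponent is $b'$, and $\|\cdot\|_{b_1\to b_2}$ is the operator norm from $L^{b_1}$ to $L^{b_2}$. We regard $\dot H^2$ as a subspace of $L^r$. We put $F(u)=|u|^\alpha u$, $\langle t\rangle=1+|t|$, $D=-i\nabla$ and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. HLS stands for the Hardy--Littlewood--Sobolev inequality.

The letters $K,M$ denote numbers in $2^{\mathbb Z}$. Fix a smooth, real, radial function $\vartheta$ supported in $\frac12\leq|\xi|\leq2$, with $\sum_K\vartheta(\xi/K)^2=1$ for $\xi\ne0$. We set
$$
P_K=\vartheta(D/K),\qquad f_K=P_Kf,\qquad f_{<M}=\sum_{K<M}P_K^2f.
$$
We will use the refined Sobolev inequality \cite{GMO}
\begin{equation}\label{refined}
\|f\|_r\lesssim\|\Delta f\|_2^{2/r}\Big(\sup_KK^{-\frac{N-4}2}\|f_K\|_\infty\Big)^{1-2/r}.
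\end{equation}

Let $\omega=\omega_m=\sqrt{m+\Delta^2}$. The map $(u,\partial_tu)\mapsto\psi=\omega u+i\partial_tu$ identifies $\mathcal E_m$ with $L^2(\R^N;\mathbb C)$. Equation \eqref{NLB} and its energy become
$$
i\partial_t\psi=\omega\psi+F(u),\qquad u=\omega^{-1}\re\psi,\qquad E_m(\psi)=\tfrac12\|\psi\|_2^2+\tfrac1r\|u\|_r^r.
$$
If $\psi(0)=\phi$, we say that $u$ has \emph{data} $(m,\phi)$. The Duhamel formula is then
\begin{equation}\label{duhamel}
u=L_m\phi-G_mF(u),
\end{equation}
where
$$
L_m\phi=\omega^{-1}\re e^{-it\omega}\phi,\qquad G_mg=\int_0^t\frac{\sin((t-s)\omega)}\omega\,g(s)\,ds.
$$
The operators $\Delta\omega_m^{-1}$ are self-adjoint contractions of $L^2$, and they are strongly continuous in $m\in[0,\infty)$.

Estimates like those in the next two lemmas go back to \cite{Lev,P07}. We include proofs because we need constants independent of $m$.

\begin{lemma}\label{decay}
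Let $1\leq b_1\leq2\leq b_2\leq\infty$, and put
$$
d=N\Big(\frac1{b_1}-\frac1{b_2}\Big),\quad\mu=N\min\Big\{\frac1{b_1}-\frac12,\frac12-\frac1{b_2}\Big\},\quad w_K=\sqrt{m+K^4},\quad\theta_K=\frac{K^4}{w_K}.
$$
The following estimates hold uniformly in $m\geq0$.
\begin{itemize}
\item[(i)] For $j=0,1,2$, $\ \|\omega^{-j}e^{it\omega}P_K\|_{b_1\to b_2}\lesssim K^dw_K^{-j}\langle\theta_Kt\rangle^{-\mu}$.
\item[(ii)] If $j\in\{1,2\}$, $2j<d\leq4j$ and $\frac d2-j<\mu$, then $\|\omega^{-j}e^{it\omega}\|_{b_1\to b_2}\lesssim|t|^{j-d/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
With $\kappa=m/w_K^2\in[0,1]$, the phase $\theta_K^{-1}\sqrt{m+|K\xi|^4}$ has radial derivative $2|\xi|^3(\kappa+(1-\kappa)|\xi|^4)^{-1/2}$. This function and its own radial derivative are positive. Hence the Hessian of the phase is positive definite on the support of $\vartheta$, uniformly in $\kappa$. Stationary phase gives (i) for $(b_1,b_2)=(1,\infty)$. The other cases follow by interpolation with the $L^2$ bound and Bernstein's inequality.

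For (ii), note that $K^dw_K^{-j}\leq\theta_K^{d/2-j}$, because $w_K\geq K^2$ and $d\leq4j$. Since $\theta_{2K}\geq4\theta_K$, we can sum (i) over $K$.
\end{proof}

For $j=1$, the hypotheses of (ii) hold for all $(b_1,b_2)$ near $(a,q)$. In particular,
\begin{equation}\label{gamma}
\|\omega^{-1}e^{it\omega}\|_{a\to q}\lesssim|t|^{-\gamma},\qquad\gamma=\frac{N-2}{N+2}=\frac1{a'}+\frac1q.
\end{equation}

\begin{lemma}\label{strichartz}
Let $(q_1,r_1)$ be close to $(q,q)$, with $\frac2{q_1}+\frac N{r_1}=\frac{N-4}2$. Uniformly in $m\geq0$,
\begin{equation}\label{str}
\|L_m\phi\|_{L^{q_1}_tL^{r_1}_x}\lesssim\|\phi\|_2,\qquad\|G_mg\|_{L^{q_1}_tL^{r_1}_x}\lesssim\|g\|_{L^a_{t,x}}.
\end{equation}
For fixed $\phi$ and $g$, the maps $m\mapsto L_m\phi$ and $m\mapsto G_mg$ are continuous from $[0,\infty)$ to $S(\R)$.
\end{lemma}

\begin{proof}
Lemma \ref{decay}(ii) gives $\|\omega^{-2}e^{it\omega}\|_{r_1'\to r_1}\lesssim|t|^{-2/q_1}$, so the first estimate follows from $TT^*$ and HLS. The second follows from HLS and Lemma \ref{decay}(ii) with $j=1$ and $(b_1,b_2)=(a,r_1)$.

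For the continuity we may assume, by density, that $\widehat\phi\in C_c^\infty(\R^N\setminus\{0\})$ and $\widehat g\in C_c^\infty(\R\times(\R^N\setminus\{0\}))$. Then both functions are continuous in $m$, with values in $L^q_x$, at each time. By Lemma \ref{decay}(i), their $L^q_x$ norms are $O(\langle t\rangle^{-1})$ for bounded $m$. Dominated convergence completes the proof.
\end{proof}

Finally, $\|\omega+\Delta\|_{2\to2}\leq\sqrt m$. Hence the classical Strichartz estimate for $e^{it\Delta}$ (see \cite{Caz}) shows that the solution of $i\partial_t\psi=\omega\psi+g_1+g_2$ on a compact interval $J\ni0$ satisfies
\begin{equation}\label{str2}
\|\psi\|_{C(J;L^2)}+\|\psi\|_{L^{a'}(J\times\R^N)}\leq c(\sqrt m|J|)\big(\|\psi(0)\|_2+\|g_1\|_{L^a_{t,x}}+\|g_2\|_{L^1_tL^2_x}\big).
\end{equation}

\section{Local well-posedness and stability}\label{local}

The results of this section also hold with $-F$ in place of $F$, after changing the sign of the potential energy. We note that
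\begin{equation}\label{nonlinear}
\|F(u+w)-F(u)\|_{L^a(I\times\R^N)}\lesssim\|u\|_{S(I)}^\alpha\|w\|_{S(I)}+\|w\|_{S(I)}^p.
\end{equation}
By \eqref{str} and \eqref{nonlinear}, the contraction mapping principle solves \eqref{duhamel} in $S(J)$ when $\|L_m\phi\|_{S(J)}$ is small. This is the case if $J\ni0$ is short.

By \eqref{str2}, $\psi\in C(J;L^2)\cap L^{a'}_{t,x}$. In particular $F(u)\partial_tu\in L^1(J\times\R^N)$. The increments of $\frac1r\|u\|_r^r$ and of $-\frac12\|\psi\|_2^2$ both equal the integral of this function, so the energy is conserved. Estimate \eqref{str2} also shows that a solution extends beyond any finite endpoint near which its $S$ norm is finite. Uniqueness is the case $e=0$ of the next lemma.

\begin{lemma}[Stability]\label{stability}
For every $L>0$ there are $\varepsilon_0,C>0$, independent of $m$, with the following property. Let $I\ni0$ be an interval, let $\phi\in L^2$, and suppose that
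$$
\widetilde u=L_m\phi-G_mF(\widetilde u)+e\ \text{ on }I,\qquad\|\widetilde u\|_{S(I)}\leq L,\qquad\|e\|_{S(I)}\leq\varepsilon\leq\varepsilon_0.
$$
Then the solution $u$ with data $(m,\phi)$ exists on $I$, and $\|u-\widetilde u\|_{S(I)}\leq C\varepsilon$.
\end{lemma}

\begin{proof}
Consider $t\geq0$. Divide this part of $I$ into $O_L(1)$ intervals, with endpoints $0=s_0<s_1<\cdots$, on which $\widetilde u$ is small in $S$. Let $A(t)=\|u-\widetilde u\|_{S([0,t])}$. As long as $u$ exists, \eqref{str} and \eqref{nonlinear} give
$$
A(t)\leq\varepsilon+cL^\alpha A(s_j)+\tfrac12A(t)+cA(t)^p,\qquad s_j\leq t\leq s_{j+1}.
$$
A continuity argument and induction on $j$ yield $A(t)\leq C\varepsilon$. Hence $u$ exists on all of $I$.
\end{proof}

\begin{corollary}\label{continuity}
Let $u_n$ and $U$ have data $(m_n,\phi_n)$ and $(m,\phi)$, where $m_n\to m$ and $\phi_n\to\phi$ in $L^2$. If $U$ is a solution on $I\ni0$ and $U\in S(I)$, then $u_n$ exists on $I$ for large $n$, and $u_n\to U$ in $S(I)$. If $I$ is compact, the associated functions $\psi_n$ converge in $C(I;L^2)$.
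\end{corollary}

\begin{proof}
Apply Lemma \ref{stability} with $\widetilde u=U$ and data $(m_n,\phi_n)$. The error tends to zero by Lemma \ref{strichartz}. The last assertion follows from \eqref{str2}, since $\|\omega_{m_n}-\omega_m\|_{2\to2}\to0$.
\end{proof}

\section{Critical solutions}\label{critical}

Let $\Lambda(E)$ be the supremum of $\|u\|_{S(J)}$ over all $m\geq0$, all compact intervals $J$ and all solutions of \eqref{NLB} on $J$ with energy at most $E$. Put $E_c=\sup\{E:\Lambda(E)<\infty\}$. By \eqref{str} and a continuity argument, $E_c>0$. Solutions with energy below $E_c$ are global.

In this section and the next we assume that $E_c<\infty$. A maximal solution, for some $m\geq0$, is called \emph{critical} if it has energy $E_c$ and infinite $S$ norm in both time directions.

\begin{lemma}\label{bubble}
There is $c_*>0$ with the following property. If $E[u]\leq E_c+1$ and $\|u\|_{S(J)}=1$, then $\lambda^{\frac{N-4}2}|P_{1/\lambda}u(t,x)|\geq c_*$ for some $t\in J$, $x\in\R^N$ and $\lambda\in2^{\mathbb Z}$.
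\end{lemma}

\begin{proof}
By \eqref{str}, $u$ is bounded in $L^{q_1}(J;L^{r_1})$ for some $q_1<q$. Since $S(J)$ is an interpolation space between this space and $L^\infty(J;L^r)$, we have $\sup_J\|u(t)\|_r\gtrsim1$. Now use \eqref{refined}.
\end{proof}

\begin{lemma}\label{PS}
Let $u_n$ be the maximal solutions with data $(m_n,\phi_n)$. Assume that $\limsup E[u_n]\leq E_c$, that $|P_1u_n(0,0)|\geq c_*$, and that the $S$ norms of $u_n$ over $t\geq0$ and over $t\leq0$ both tend to $\infty$ (they may equal $\infty$). Then a subsequence of $(m_n,\phi_n)$ converges in $[0,\infty)\times L^2$ to the data of a critical solution.
\end{lemma}

\begin{proof}
We have $m_nc_*^2\lesssim E[u_n]$. So we may assume that $m_n\to m$ and $\phi_n\rightharpoonup\phi$ in $L^2$. Then $u_n(0)\to\omega_m^{-1}\re\phi$ weakly in $\dot H^2$ and, along a subsequence, almost everywhere. Hence $\phi\neq0$. The Brezis--Lieb lemma gives
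\begin{equation}\label{decoupling}
E_{m_n}(\phi_n)=E_m(\phi)+E_{m_n}(\phi_n-\phi)+o(1).
\end{equation}

Suppose that $\|\phi_n-\phi\|_2$ is bounded below along a subsequence. Then both terms on the right of \eqref{decoupling} are eventually below some $E<E_c$. So the solutions $U$ and $W_n$ with data $(m,\phi)$ and $(m_n,\phi_n-\phi)$ are global and bounded in $S(\R)$.

We claim that $W_n\to0$ almost everywhere along a subsequence. Indeed, $(W_n,\partial_tW_n)$ is bounded in $L^\infty_t(\dot H^2\times L^2)$. By Rellich's theorem, a subsequence converges almost everywhere, and weakly in $S(\R)$, to some $W$. Then $F(W_n)\rightharpoonup F(W)$ in $L^a_{t,x}$. Test \eqref{duhamel} against functions whose spatial Fourier transform lies in $C_c^\infty(\R\times(\R^N\setminus\{0\}))$ and pass to the limit. This gives $W=-G_mF(W)$, so $W=0$ by Lemma \ref{stability}.

It follows that $|W_n|^a\rightharpoonup0$ in $L^p_{t,x}$ and $|W_n|^{\alpha a}\rightharpoonup0$ in $L^{p'}_{t,x}$. Consequently
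$$
\|F(U+W_n)-F(U)-F(W_n)\|_{L^a_{t,x}}^a\lesssim\iint\big(|U|^{\alpha a}|W_n|^a+|U|^a|W_n|^{\alpha a}\big)\to0.
$$
Together with Lemma \ref{strichartz}, this shows that $\widetilde u=U+W_n$ satisfies the hypotheses of Lemma \ref{stability} for the data $(m_n,\phi_n)$, with an error tending to zero. So $u_n$ is bounded in $S(\R)$, a contradiction.

Thus $\phi_n\to\phi$ in $L^2$. By Corollary \ref{continuity}, the solution with data $(m,\phi)$ has infinite $S$ norm in both directions. Its energy is at most $E_c$, and hence equals $E_c$.
\end{proof}

Critical solutions exist. To see this, take solutions with energy at most $E_c+\frac1n$ whose $S$ norms tend to infinity. For each one, choose an interval with $S$ norm $1$ such that the norms on both sides of it tend to infinity. Apply Lemma \ref{bubble} on that interval, translate and rescale, and apply Lemma \ref{PS}.

Now let $u$ be any critical solution, with lifespan $I$. Write $I=\bigcup_{k\in\mathbb Z}J_k$, where the $J_k$ are consecutive compact intervals with $\|u\|_{S(J_k)}=1$. Let $t_k,x_k,\lambda_k$ be given by Lemma \ref{bubble} on $J_k$. Constants may now depend on $u$, but not on $k$.

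\begin{proposition}\label{compact}
The following statements hold.
\begin{itemize}
\item[(i)] There are compact sets $\mathcal K\subset L^2$ and $\mathcal C\subset\dot H^2$ such that, for all $k$ and $t\in J_k$,
$$
\lambda_k^{\frac N2}\psi(t,x_k+\lambda_k\cdot)\in\mathcal K,\qquad\lambda_k^{\frac{N-4}2}u(t,x_k+\lambda_k\cdot)\in\mathcal C.
$$
\item[(ii)] $|J_k|\sim\lambda_k^2$, $\ \lambda_{k+1}\sim\lambda_k$, $\ |x_{k+1}-x_k|\lesssim\lambda_k$ and $\ m\lambda_k^4\lesssim1$.
\item[(iii)] $\int_{J_k}\|u(t)\|_r^r\,dt\gtrsim|J_k|$.
\end{itemize}
\end{proposition}

\begin{proof}
Let
\begin{equation}\label{uk}
u^k(t,x)=\lambda_k^{\frac{N-4}2}u(t_k+\lambda_k^2t,x_k+\lambda_kx).
\end{equation}
It is enough to show that every sequence of indices has a subsequence along which the assertions hold. By Lemma \ref{PS}, we may assume that the data of $u^k$ converge to those of a critical solution $U$. In particular $m\lambda_k^4$ is bounded and $U(0)\neq0$.

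Choose a compact interval $J'$ in the lifespan of $U$ on which $U$ has $S$ norm greater than $3$ on each side of $0$. By Corollary \ref{continuity}, $u^k\to U$ in $S(J')\cap C(J';\dot H^2)$, and the associated functions $\psi^k$ converge in $C(J';L^2)$. So the rescaled intervals $\lambda_k^{-2}(J_k-t_k)$ and $\lambda_k^{-2}(J_{k+1}-t_k)$ eventually lie in $J'$. Their lengths are bounded below, since $|u^k|^q$ converges in $L^1(J'\times\R^N)$.

This proves everything except the bound on $y_k=(x_{k+1}-x_k)/\lambda_k$. For that, put $K=\lambda_k/\lambda_{k+1}\sim1$. Then $|P_Ku^k(t,y_k)|\gtrsim1$ for some $t\in J'$. Since $P_K$ maps compact subsets of $\dot H^2$ to compact subsets of $C_0(\R^N)$, the sequence $y_k$ is bounded.
\end{proof}

\section{A virial estimate}\label{virial}

The aim of this section is the following inequality.

\begin{proposition}\label{key}
For every critical solution there is $C$ such that
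$$
\sum_{k=j}^l\lambda_k^2\leq C(\lambda_j^2+\lambda_l^2)\qquad\text{for all }j\leq l.
$$
\end{proposition}

We begin with the vector field. Its size does not depend on the positions of the points $x_k$.

\begin{lemma}\label{field}
There are $c_0,c_1>0$, depending only on $N$, with the following property. Given $0<\varepsilon\leq\frac14$ and finitely many balls $B(x_k,\ell_k)$, there are a Lipschitz map $X:\R^N\to\R^N$ and symmetric matrices $0\leq A_k\leq\mathrm{Id}$ such that
$$
\|X\|_\infty\leq\varepsilon^{-2}\Big(\sum_k\ell_k^N\Big)^{1/N},\qquad\|\nabla X\|_\infty\leq c_1,\qquad\tr A_k\geq c_0,
$$
and $|\nabla X-A_k|\leq c_1\varepsilon$ almost everywhere on $B(x_k,\ell_k)$.
\end{lemma}

\begin{proof}
{\bf Step 1: a covering.} The function
$$
\varrho(x)=\max\Big\{\min_k\ell_k,\ \max_k\Big(\frac{\ell_k}\varepsilon-\varepsilon|x-x_k|\Big)\Big\}
$$
is positive and $\varepsilon$-Lipschitz. Put $\varrho_k=\varrho(x_k)\geq\ell_k/\varepsilon$ and $B_k=B(x_k,\varrho_k)$. For each $k$ there is $j$ with $\varrho_k=\ell_j/\varepsilon-\varepsilon|x_k-x_j|$, and then $B_k\subset B(x_j,\ell_j/\varepsilon^2)$.

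Select balls greedily, in order of decreasing radius. This gives a disjoint subfamily $(B_i)_{i\in\mathcal I}$ such that every $B_k$ meets some $B_i$, $i\in\mathcal I$, with $\varrho_i\geq\varrho_k$. For such a pair $|x_k-x_i|\leq2\varrho_i$, so $\varrho_k\geq\varrho_i/2$ and
\begin{equation}\label{inclusion}
B(x_i,2\varrho_i)\subset B(x_k,8\varrho_k).
\end{equation}
Define $R$ by $R^N=\sum_{i\in\mathcal I}\varrho_i^N$. Comparing volumes, $R^N\leq\varepsilon^{-2N}\sum_k\ell_k^N$.

{\bf Step 2: a transport problem.} Let $\Omega$ be the closed ball of radius $R$ about the origin, so that $|\Omega|=\sum_{i\in\mathcal I}|B_i|$. Consider the families $(f_i)_{i\in\mathcal I}$ of nonnegative functions on $\Omega$ with $\sum_if_i=1$ and $\int f_i=|B_i|$. They form a nonempty, convex, weak-$*$ compact set. Choose one that minimizes
$$
\sum_{i\in\mathcal I}|B_i|\,|x_i-y_i|^2,\qquad\text{where }y_i=\frac1{|B_i|}\int_\Omega yf_i(y)\,dy,
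$$
and put $z_i=x_i-y_i$. Differentiating along segments, we see that, with the $z_i$ held fixed, this family maximizes $\sum_i\int(z_i\cdot y)f_i\,dy$ over the same set.

By Kantorovich duality \cite[Theorem 5.10]{Vil}, there are numbers $d_i$ such that each $f_i$ vanishes almost everywhere outside
$$
C_i=\{y\in\Omega:z_i\cdot y-d_i=g(y)\},\qquad\text{where }g(y)=\max_{j\in\mathcal I}(z_j\cdot y-d_j).
$$
The set $C_i$ is compact and convex. It therefore contains $y_i$, and $|C_i|\geq|B_i|$ because $f_i\leq1$. So there is a unit vector $n_i$ with $y_i+\varrho_in_i\in C_i$.

Now define
$$
\Phi(x)=\max_{y\in\Omega}\big(x\cdot y-g(y)-\tfrac12|y|^2\big).
$$
This is the Legendre transform of a $1$-strongly convex function. Hence $0\leq\nabla^2\Phi\leq\mathrm{Id}$, and $\nabla\Phi(x)\in\Omega$ is the maximizer. Since $g(y')\geq z_i\cdot y'-d_i$, with equality on $C_i$, we have $\nabla\Phi(z_i+y)=y$ for all $y\in C_i$. In particular,
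$$
\nabla\Phi(x_i+\varrho_in_i)-\nabla\Phi(x_i)=\varrho_in_i.
$$
As $\nabla\Phi$ is $1$-Lipschitz, for $|w|\leq\varrho_i/4$ we get
$$
\int_0^{\varrho_i}\partial_{n_i}^2\Phi(x_i+w+sn_i)\,ds\geq\frac{\varrho_i}2.
$$
Integrating over $w\perp n_i$ and using $\Delta\Phi\geq\partial_{n_i}^2\Phi\geq0$, we obtain
\begin{equation}\label{laplace}
\int_{B(x_i,2\varrho_i)}\Delta\Phi\,dx\gtrsim\varrho_i^N.
\end{equation}

{\bf Step 3: smoothing.} Fix $0\leq\rho\in C_c^\infty(B(0,9))$ with $\int\rho=1$ and $\rho\gtrsim1$ on $B(0,8)$. Set
$$
Y(x,s)=\int\nabla\Phi(x+sy)\rho(y)\,dy,\qquad X(x)=Y(x,\varrho(x)),\qquad A_k=\nabla_xY(x_k,\varrho_k).
$$
Then $|Y|\leq R$, $0\leq\nabla_xY\leq\mathrm{Id}$, $|\partial_sY|\leq9$ and $|\nabla_{x,s}\nabla_xY|\lesssim1/s$. Since $|\nabla\varrho|\leq\varepsilon$ and $\ell_k\leq\varepsilon\varrho_k$, the bounds on $X$, $\nabla X$ and $\nabla X-A_k$ follow. Finally, \eqref{inclusion} and \eqref{laplace} give $\tr A_k\gtrsim\varrho_k^{-N}\varrho_i^N\geq1$.
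\end{proof}

The usual virial identity needs several derivatives of $X$. To get by with one, we apply it to each Littlewood--Paley piece. For a bounded Lipschitz field $X$, let $D_X=X\cdot\nabla+\frac12\dv X$, which is skew-symmetric, and set
\begin{equation}\label{Z}
Z(t)=-\sum_{K\geq M}\langle\partial_tu_K,D_Xu_K\rangle.
\end{equation}
For real $f\in\dot H^2$, put $R_Kf=P_KD_XP_Kf-X\cdot\nabla P_K^2f$ and
\begin{equation}\label{V}
\begin{split}
\mathcal V(f;X,M)={}&\sum_{K\geq M}\langle\Delta^2f_K,D_Xf_K\rangle+\sum_{K\geq M}\langle F(f),R_Kf\rangle\\
&-\frac1r\int(\dv X)|f|^r\,dx-\langle F(f),X\cdot\nabla f_{<M}\rangle.
\end{split}
\end{equation}
Both series converge absolutely. For the first, integration by parts gives
\begin{equation}\label{stress}
\langle\Delta^2f_K,D_Xf_K\rangle=\sum_{j,l}\int\partial_lX_j\,\Sigma_{jl}(f_K)\,dx,\qquad\|\Sigma_{jl}(f_K)\|_1\lesssim\|\Delta f_K\|_2^2,
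\end{equation}
where
$$
\Sigma_{jl}(g)=\Delta g\,\partial_j\partial_lg-\partial_l\Delta g\,\partial_jg+\tfrac12\delta_{jl}\big(g\Delta^2g-|\Delta g|^2\big).
$$
For the second, let $h_K$ be the kernel of $P_K$. Then
\begin{equation}\label{RK}
R_Kf(x)=\int h_K(x-y)\Big[(X(y)-X(x))\cdot\nabla f_K(y)+\tfrac12\dv X(y)f_K(y)\Big]dy.
\end{equation}
Therefore
\begin{equation}\label{domination}
|R_Kf|\lesssim\|\nabla X\|_\infty\big(K^{N-2}\langle K\cdot\rangle^{-2N}\big)*|\Delta f|.
\end{equation}
The sum over $K$ of the right side is at most $c\|\nabla X\|_\infty|x|^{2-N}*|\Delta f|$. This function is in $L^r$ by HLS, and $F(f)\in L^{r'}$.

\begin{lemma}\label{identity}
If $u$ is a solution of \eqref{NLB} on $[s_1,s_2]$, then
$$
Z(s_2)-Z(s_1)=\int_{s_1}^{s_2}\mathcal V(u(t);X,M)\,dt.
$$
\end{lemma}

\begin{proof}
Each $u_K$ is of class $C^2$ in time with values in $H^4$. Since $D_X$ is skew-symmetric, the term containing $m$ drops out and
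$$
-\frac d{dt}\langle\partial_tu_K,D_Xu_K\rangle=\langle\Delta^2u_K,D_Xu_K\rangle+\langle F(u),R_Ku\rangle+\langle F(u),X\cdot\nabla P_K^2u\rangle.
$$
We have $F(u)\in L^\infty_tL^{r'}_x\cap L^a_{t,x}$ and $r'<\frac{2N}{N+2}<a$. Hence $F(u)\in L^1_tL^{2N/(N+2)}_x$, while $\nabla u\in C_tL^{2N/(N-2)}_x$. So we may integrate in time and sum over $K\geq M$. The last terms add up to $\langle F(u),X\cdot\nabla(u-u_{<M})\rangle$, and $\langle F(u),X\cdot\nabla u\rangle=-\frac1r\int(\dv X)|u|^r$ for almost every $t$.
\end{proof}

\begin{lemma}\label{positive}
Let $\mathcal C\subset\dot H^2$ be compact and let $\eta>0$. There is $\varepsilon\in(0,\frac14]$ such that
$$
\mathcal V(f;X,M)\geq\frac{2c_0}N\|f\|_r^r-\eta\qquad\text{for all }f\in\mathcal C,
$$
provided that $M\leq\varepsilon$, $M\|X\|_\infty\leq1$, $\|\nabla X\|_\infty\leq c_1$, and $|\nabla X-A|\leq c_1\varepsilon$ on $B(0,1/\varepsilon)$ for some symmetric matrix $0\leq A\leq\mathrm{Id}$ with $\tr A\geq c_0$.
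\end{lemma}

\begin{proof}
Otherwise there are counterexamples $f^n,X^n,M_n,A^n$ with $\varepsilon_n\to0$, $f^n\to f$ in $\dot H^2$ and $A^n\to A$. By Bernstein's inequality, the last term in \eqref{V} is $O(\|\Delta f^n_{<M_n}\|_2)$, which tends to zero.

By \eqref{stress} and \eqref{domination}, the other three terms are continuous in $f$, uniformly in $X^n$ and $M_n$. So we may replace $f^n$ by $f$. Now $\nabla X^n\to A$ boundedly and locally uniformly. By dominated convergence, the three terms converge to their values for $X(x)=Ax$, as given by \eqref{stress} and \eqref{RK}, with the sums taken over all $K$.

The first limit is
$$
2\sum_K\sum_{j,l}A_{jl}\int\nabla\partial_jf_K\cdot\nabla\partial_lf_K\,dx\geq0.
$$
For $X=Ax$, the operator $R_K-\frac12(\tr A)P_K^2$ is a Fourier multiplier whose symbol is a fixed multiple of $A\xi\cdot\nabla_\xi[\vartheta(\xi/K)^2]$. These symbols add up to zero, so $\sum_KR_Kf=\frac12(\tr A)f$. The second and third limits therefore add up to
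$$
\Big(\frac12-\frac1r\Big)(\tr A)\|f\|_r^r\geq\frac{2c_0}N\|f\|_r^r.
$$
This is a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{key}]
By Proposition \ref{compact}(iii), we can fix $\eta>0$ such that $\frac{2c_0}N\int_{J_k}\|u\|_r^r\,dt\geq2\eta|J_k|$ for all $k$. Let $\varepsilon$ be given by Lemma \ref{positive} for this $\eta$ and the set $\mathcal C$ of Proposition \ref{compact}. Neither number depends on $j$ or $l$.

Let $J=J_j\cup\dots\cup J_l=[s_1,s_2]$. Apply Lemma \ref{field} to the balls $B(x_k,\lambda_k/\varepsilon)$, $j\leq k\leq l$. Let $M$ be the largest dyadic number with
$$
M\leq\varepsilon^3\Big(\sum_{k=j}^l\lambda_k^2\Big)^{-1/2}.
$$
Then $M^{-2}\sim|J|$ and $M\lambda_k\leq\varepsilon$. Also $M\|X\|_\infty\leq1$, because the $\ell^N$ norm is at most the $\ell^2$ norm.

The value of $\mathcal V$ does not change under
$$
(f,X,M)\mapsto\big(\lambda_k^{\frac{N-4}2}f(x_k+\lambda_k\cdot),\ \lambda_k^{-1}X(x_k+\lambda_k\cdot),\ \lambda_kM\big).
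$$
So Lemma \ref{positive} applies at every $t\in J_k$, and Lemma \ref{identity} gives
$$
Z(s_2)-Z(s_1)\geq\eta|J|\gtrsim M^{-2}.
$$
On the other hand, for $t\in J_k$,
$$
|Z(t)|\lesssim\sum_{K\geq M}\Big(\frac1{MK}+\frac1{K^2}\Big)\|P_K\psi(t)\|_2^2\lesssim M^{-2}\varpi(M\lambda_k),
$$
where $\varpi(s)=\sup_{\phi\in\mathcal K}\sum_K\min\{1,s/K\}\|P_K\phi\|_2^2$. Since $\mathcal K$ is compact, $\varpi(s)\to0$ as $s\to0$. Hence $M\max\{\lambda_j,\lambda_l\}\gtrsim1$, which is the claim.
\end{proof}

\section{Self-similar solutions}\label{selfsimilar}

Throughout this section $u$ is as in Theorem \ref{rigidity}, $\omega=-\Delta$ and $f=\mp F(u)$, so that $\partial_t^2u+\Delta^2u=f$. We write $x=(x_1,x')$, $\xi=(\xi_1,\xi')$ and
$$
\|g\|_{Y^b}=\sup_{T>0}\|g\|_{L^b([T,2T]\times\R^N)},\qquad\mathcal T(R)=\|\one_{\{x_1>R\sqrt t\}}u\|_{Y^q}.
$$
Rescaling $u$ does not change $\mathcal T$. By Corollary \ref{continuity}, there is $\delta_0>0$ such that the rescalings of $u$ form a precompact subset of $S([1,1+\delta_0])$. Consequently,
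\begin{equation}\label{tight}
u\in Y^q,\qquad f\in Y^a,\qquad\mathcal T(R)\to0\quad\text{as }R\to\infty.
\end{equation}

We will use two elementary facts. First,
\begin{equation}\label{herz}
\sup_{T>0}\Big\|\int_0^\infty|t-s|^{-\gamma}\|g(s)\|_a\,ds\Big\|_{L^q_t([T,2T])}\lesssim\|g\|_{Y^a}.
\end{equation}
To see this, scale to $T=1$. HLS handles $s\sim1$. The range $s\sim2^j$ contributes $O(2^{j/a'})$ for very negative $j$ and $O(2^{-j/q})$ for large $j$.

Second, a function $\nu(\xi_1)$ of bounded variation is a Fourier multiplier on $L^b$ for $1<b<\infty$, since it is a superposition of indicators of half-spaces. Its multiplier norm is controlled by its supremum and its total variation.

Next we record that $u$ does not radiate, as in the reduced Duhamel formula of \cite{TVZ}. By compactness, $\psi(t)$ is concentrated at frequencies $|\xi|\sim t^{-1/2}$. Hence $e^{it\omega}\psi(t)\rightharpoonup0$ both as $t\to0$ and as $t\to\infty$. Since $f$ is real, the Duhamel formula gives
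\begin{equation}\label{noradiation}
\int_0^\infty e^{\pm is\omega}f(s)\,ds=0\quad\text{in }\mathcal S'(\R^N).
\end{equation}
The integral converges absolutely against each Schwartz function $\varphi$, because $\|e^{is\omega}\varphi\|_{a'}\lesssim\langle s\rangle^{-2/a'}$ and $f\in Y^a$. It also follows that, for almost every $t$,
\begin{equation}\label{representation}
u(t)=\int_0^t\frac{\sin((t-s)\omega)}\omega f(s)\,ds,\qquad\int_0^\infty\omega^{-1}e^{\pm i(t-s)\omega}f(s)\,ds=0.
\end{equation}
Indeed, these integrals converge absolutely in $L^q$ by \eqref{gamma} and \eqref{herz}, and it suffices to test them against $\varphi$ with $\widehat\varphi\in C_c^\infty(\R^N\setminus\{0\})$.

We will move to complex frequencies. Given $v>0$ and $\beta\geq0$, put
$$
\zeta=\xi+i\beta e_1,\qquad\zeta^2=\zeta\cdot\zeta=|\xi|^2-\beta^2+2i\beta\xi_1,\qquad\eta_\pm=\pm2\xi_1-v.
$$
Then
\begin{equation}\label{modes}
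\frac{\sin(\tau\zeta^2)}{\zeta^2}=\sum_\pm\frac{\pm i}{2\zeta^2}e^{\mp i\tau\zeta^2},\qquad e^{-\beta v\tau}e^{\mp i\tau\zeta^2}=e^{\beta\tau\eta_\pm}e^{\mp i\tau(|\xi|^2-\beta^2)}.
\end{equation}
Moreover,
\begin{equation}\label{sine}
\Big|\frac{\sin(\tau\zeta^2)}{\zeta^2}\Big|\leq\tau e^{2\beta|\xi_1|\tau}\qquad\text{for }\tau\geq0.
\end{equation}

\subsection{Gaussian decay}
Let $\sigma=\sqrt p>1$.

\begin{lemma}\label{gauss}
There is $c>0$ such that $\mathcal T(R)\lesssim e^{-cR^2}$.
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{recursion}
\mathcal T(R)\leq C\,\mathcal T(R/\sigma)^p+Ce^{-c'R^2}.
\end{equation}
Put $v=R/2$ and $\delta=\frac12(1-\sigma^{-1})$. By scaling, it is enough to estimate $u$ for $1\leq t\leq1+\delta$.

Let $\chi(w)=\pi^{-1/2}\int_0^\infty e^{-(w-y)^2}dy$. This entire function satisfies $\chi(w)+\chi(-w)=1$, and $|\chi(w)|\leq e^{(\im w)^2-(\re w)^2}$ when $\re w\leq0$. With $\chi_\pm=\chi(\pm2\zeta_1-v)$, define the entire function of $\zeta$
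$$
\Gamma(\tau,\zeta)=\one_{\tau>0}\frac{\sin(\tau\zeta^2)}{\zeta^2}-\frac{1-e^{-\zeta^2}}{\zeta^2}\sum_\pm\frac{\pm i}2\chi_\pm e^{\mp i\tau\zeta^2}.
$$
By \eqref{representation},
\begin{equation}\label{green}
u(t)=\int_0^\infty\Gamma(t-s,D)f(s)\,ds.
\end{equation}
By Lemma \ref{decay}(ii), uniformly in $v$,
\begin{equation}\label{unweighted}
\|\Gamma(\tau,D)\|_{b_1\to b_2}\lesssim|\tau|^{1-\frac N2(\frac1{b_1}-\frac1{b_2})}\qquad\text{for }(b_1,b_2)\text{ near }(a,q).
\end{equation}

To estimate $\Gamma$ at complex frequencies, use \eqref{modes} to write
$$
\Gamma(\tau,\zeta)=\one_{\tau>0}\,e^{-\zeta^2}\frac{\sin(\tau\zeta^2)}{\zeta^2}+\frac{1-e^{-\zeta^2}}{\zeta^2}\sum_\pm\frac{\pm i}2(\one_{\tau>0}-\chi_\pm)e^{\mp i\tau\zeta^2}.
$$
We always have $|\one_{\tau>0}-\chi_\pm|\lesssim e^{4\beta^2}$. When $\tau\eta_\pm>0$, this improves to $e^{4\beta^2-\eta_\pm^2}$. Hence
$$
|\one_{\tau>0}-\chi_\pm|\,e^{\beta\tau\eta_\pm}\lesssim e^{4\beta^2+\beta^2\tau^2}.
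$$
Also, $|(1-e^{-\zeta^2})/\zeta^2|\leq\int_0^1e^{y(\beta^2-|\xi|^2)}dy\lesssim e^{\beta^2}\langle\xi\rangle^{-2}$. Now let $\tau=t-s$, so that $\tau\leq2$ and $|\tau|\leq2(1+s)$. Using \eqref{sine} for the first term, we obtain
$$
|\Gamma(\tau,\xi+i\beta e_1)|\lesssim e^{\beta v\tau+C_0\beta^2(1+s)^2}\langle\xi\rangle^{-2}
$$
with an absolute constant $C_0$. By a contour shift, $\Gamma(\tau,\xi+i\beta e_1)$ is the symbol of $e^{\beta x_1}\Gamma(\tau,D)e^{-\beta x_1}$.

Consider the operator
$$
Q(t,s)=\one_{\{x_1>R\sqrt t\}}\,\Gamma(t-s,D)\,\one_{\{x_1\leq R\sqrt s/\sigma\}}.
$$
We have $R\sqrt t\geq v(1+t)-\delta v$ and $R\sqrt s/\sigma\leq(1-2\delta)v(1+s)$. Thus
$$
R\sqrt t-R\sqrt s/\sigma\geq v\tau+\delta v(1+s).
$$
The embedding $H^2\subset L^r$ now gives
$$
\|Q(t,s)\|_{2\to r}\lesssim e^{-\beta\delta v(1+s)+C_0\beta^2(1+s)^2}.
$$
For $\beta=\delta v/(2C_0(1+s))$ the right side is $e^{-\delta^2v^2/(4C_0)}$.

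The exponent of $|\tau|$ in \eqref{unweighted} is an affine function of $(\frac1{b_1},\frac1{b_2})$ that vanishes at $(\frac12,\frac1r)$. Choose $(b_1,b_2)$ near $(a,q)$ so that $(\frac1a,\frac1q)$ lies strictly between these two points. The Riesz--Thorin theorem gives
$$
\|Q(t,s)\|_{a\to q}\lesssim e^{-c'R^2}|t-s|^{-\gamma}.
$$
In \eqref{green}, split $f$ along $x_1=R\sqrt s/\sigma$. The outer part has $Y^a$ norm $\mathcal T(R/\sigma)^p$, and we estimate it with \eqref{unweighted}. For the inner part we use the bound on $Q$. In view of \eqref{herz}, this proves \eqref{recursion}.

To iterate, fix $\epsilon>0$ with $C\epsilon^{p-1}\leq\frac12$. By \eqref{tight}, there is $R_0$ with $\mathcal T(R_0)\leq\epsilon/e$ and $Ce^{-c'R_0^2/2}\leq\epsilon/2$. Let $c=\min\{c'/2,R_0^{-2}\}$ and $R_n=\sigma^nR_0$. Since $pR_n^2=R_{n+1}^2$, induction and \eqref{recursion} give $\mathcal T(R_n)\leq\epsilon e^{-cR_n^2}$. As $\mathcal T$ is nonincreasing, the lemma follows with a smaller $c$.
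\end{proof}

\subsection{A Carleman inequality}
Fix $v>0$ and $h\geq0$, and let $z=x_1-vt-h$.

\begin{lemma}\label{carleman}
Let $\Pi\in C^\infty(\R^{N-1})$ be constant outside a compact set and vanish near the unit sphere. If $\beta>0$ and $e^{\beta z}f\in Y^a$, then
$$
\|e^{\beta z}\Pi(D'/\beta)u\|_{Y^q}\leq C\|e^{\beta z}f\|_{Y^a},
$$
where $C$ depends only on $\Pi$ and $N$.
\end{lemma}

\begin{proof}
We may take $h=0$. The operator $\Pi(D'/\beta)$ is convolution in $x'$ with a finite measure whose norm does not depend on $\beta$. It commutes with the weight and preserves the linear identities \eqref{noradiation} and \eqref{representation}. So, within this proof, $u$ and $f$ will stand for $\Pi(D'/\beta)u$ and $\Pi(D'/\beta)f$.

For $0\leq b\leq\beta$, let $g_b=e^{bz}f$. Then $|g_b|\leq g^*:=(1+e^{\beta z})|f|\in Y^a$. With $\zeta=\xi+ibe_1$, put $\widehat f(s,\zeta)=e^{bvs}\widehat{g_b}(s,\xi)$. For almost every $s$, this function is continuous in $b\in[0,\beta]$ with values in $L^{a'}_\xi$, by the Hausdorff--Young inequality. It satisfies the Cauchy--Riemann equation $\partial_b\widehat f=i\partial_{\xi_1}\widehat f$ in the sense of distributions.

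{\bf Step 1: no radiation at complex frequencies.} We claim that, for $0\leq b\leq\beta$,
\begin{equation}\label{H}
H_\pm(b,\xi):=\int_0^\infty e^{\pm is\zeta^2}\widehat f(s,\zeta)\,ds=0\qquad\text{on }\{\eta_\pm>0\}.
\end{equation}
The integrand equals $e^{\pm is(|\xi|^2-b^2)}e^{-sb\eta_\pm}\widehat{g_b}(s,\xi)$. The multiplier $\one_{\eta_\pm>0}e^{-sb\eta_\pm}$ has total variation at most $2$. So the pairing of the integrand with $\varphi\in C_c^\infty(\{\eta_\pm>0\})$ is bounded by $C_\varphi\langle s\rangle^{-2/a'}\|g^*(s)\|_a$, which is integrable in $s$.

Hence $H_\pm(b,\cdot)$ is a distribution on $\{\eta_\pm>0\}$ that depends continuously on $b\in[0,\beta]$ and solves the Cauchy--Riemann equation. By \eqref{noradiation} it vanishes at $b=0$. Its extension by zero to $b<0$ therefore still solves that equation. Pairing with a test function of $\xi'$, we get a holomorphic function of $\xi_1+ib$ on $\{\eta_\pm>0,\ b<\beta\}$ that vanishes for $b<0$. This proves \eqref{H}. For $b>0$ the integral converges absolutely in $L^{a'}_{\rm loc}(\{\eta_\pm>0\})$, so \eqref{H} holds almost everywhere.

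{\bf Step 2: the Fourier transform of $e^{\beta z}u$.} Fix a time $t$ at which \eqref{representation} holds, and let
$$
V(b,\xi)=\int_0^t\frac{\sin((t-s)\zeta^2)}{\zeta^2}\widehat f(s,\zeta)\,ds.
$$
Then $V(0,\cdot)=\widehat u(t)$. The function $V$ is continuous in $b\in[0,\beta]$ with values in $L^{a'}_{\rm loc}$, and it solves the Cauchy--Riemann equation. For $b>0$, \eqref{modes} and \eqref{H} give
\begin{equation}\label{faddeev}
e^{-bvt}V(b,\xi)=\sum_\pm\frac{\pm i}{2\zeta^2}\int_0^\infty\nu_\pm(t-s,\xi_1)\,e^{\mp i(t-s)(|\xi|^2-b^2)}\,\widehat{g_b}(s,\xi)\,ds,
\end{equation}
where
$$
\nu_\pm(\tau,\xi_1)=(\one_{\tau>0}-\one_{\eta_\pm>0})e^{b\tau\eta_\pm}.
$$
We have $|\nu_\pm|\leq e^{-b|\tau\eta_\pm|}$, and $\nu_\pm(\tau,\cdot)$ has total variation at most $2$.

Next, $\|V(b,\cdot)\|_{a'}$ is bounded for $b\in[0,\beta]$. On $|\xi_1|\leq v+1/b$ this follows from the definition of $V$ and \eqref{sine}. On the complement it follows from \eqref{faddeev}, because there $|\zeta^2|\geq2$ and $b|\eta_\pm|\geq2$.

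Let $\varphi\in C_c^\infty(\R^N)$. The function $V(b,\xi)\widehat\varphi(-\zeta)$ is continuous in $b$ with values in $L^1_\xi$, and it solves the Cauchy--Riemann equation. So its integral in $\xi$ does not depend on $b$. Comparing $b=0$ with $b=\beta$, we find that $e^{\beta x_1}u(t)$ is a tempered distribution with Fourier transform $V(\beta,\cdot)$. Thus \eqref{faddeev}, with $b=\beta$, is the Fourier transform of $e^{\beta z}u(t)$.

{\bf Step 3: the estimate.} Take $b=\beta$. The function $(\xi+ie_1)^2$ vanishes only on the sphere $\{\xi_1=0,\ |\xi'|=1\}$. Choose $\kappa\in C_c^\infty(\R^N)$ equal to $1$ near this sphere and to $0$ on $\R\times\operatorname{supp}\Pi$. Then
$$
\mathfrak n(\xi)=(1-\kappa(\xi))\frac{|\xi|^2}{(\xi+ie_1)^2}
$$
is a Mikhlin multiplier, and $1/\zeta^2=\mathfrak n(\xi/\beta)|\xi|^{-2}$ on the support of $\widehat{g_\beta}$. Define
$$
w(t)=\sum_\pm\frac{\pm i}2\int_0^\infty e^{\pm i(t-s)\beta^2}\,\mathfrak n(D/\beta)\,\nu_\pm(t-s,D_1)\,\omega^{-1}e^{\mp i(t-s)\omega}g_\beta(s)\,ds.
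$$
The operators $\mathfrak n(D/\beta)$ and $\nu_\pm(\tau,D_1)$ are bounded on $L^q$, uniformly in $\beta$, $v$ and $\tau$. By \eqref{gamma} and \eqref{herz}, the integral converges in $L^q$ for almost every $t$, and $\|w\|_{Y^q}\leq C\|g_\beta\|_{Y^a}$.

It remains to identify $w(t)$ with $e^{\beta z}u(t)$. Their Fourier transforms agree away from the hyperplanes $\xi_1\in\{0,\pm v/2\}$. One of them is the transform of an $L^q$ function, and the other lies in $L^{a'}$. Both therefore tend to zero in $\mathcal S'$ when multiplied by smooth cutoffs in $\xi_1$ to shrinking neighborhoods of these hyperplanes. Hence $w(t)=e^{\beta z}u(t)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{rigidity}]
Let $v,h>0$ and
$$
\mathcal N(\beta)=\|\one_{\{z>0\}}e^{\beta z}u\|_{Y^q}.
$$
On $\{z>0\}$ we have $x_1>0$ and $z\leq x_1^2/(4vt)$. So Lemma \ref{gauss} shows that $\mathcal N(\beta)<\infty$ for small $\beta>0$.

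Choose $\Pi_0\in C_c^\infty(\{|\xi'|<\sigma\})$ equal to $1$ near $\{|\xi'|\leq1\}$, and write
$$
u=(1-\Pi_0)(D'/\beta)u+\Pi_0(D'/\beta)u.
$$
To the first piece we apply Lemma \ref{carleman} with slope $\beta$ and $\Pi=1-\Pi_0$. To the second we apply it with slope $\sigma\beta$ and $\Pi=\Pi_0(\sigma\,\cdot)$. On $\{z\leq0\}$ both weights are at most $1$. On $\{z>0\}$ we have $e^{\beta z}\leq e^{\sigma\beta z}$ and $e^{\sigma\beta z}|f|=|e^{\beta z/\sigma}u|^p$. Estimating $f$ separately in these two regions, we obtain
\begin{equation}\label{bootstrap}
\mathcal N(\beta)\leq C_1+C_1\mathcal N(\beta/\sigma)^p,
\end{equation}
where $C_1\geq1$ depends only on $N$ and $\|f\|_{Y^a}$.

By iterating \eqref{bootstrap}, we see that $\mathcal N(\beta)$ is finite for every $\beta$. The function $\mathcal N$ is nondecreasing and convex, so it is continuous on $[0,\infty)$. H\"older's inequality gives $\mathcal N(\beta/\sigma)\leq\mathcal N(0)^{1-1/\sigma}\mathcal N(\beta)^{1/\sigma}$. Therefore
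$$
\mathcal N(\beta)\leq C_1+C_1\mathcal N(0)^{p-\sigma}\mathcal N(\beta)^\sigma.
$$
Fix $\eta_0\in(0,1)$ with $\eta_0^{p-\sigma}(2C_1)^\sigma<1$. If $\mathcal N(0)\leq\eta_0$, then $\mathcal N$ never takes the value $2C_1$, and so it stays below $2C_1$. Letting $\beta\to\infty$, we get $u=0$ on $\{z>0\}$.

We have shown that the function
$$
\Theta(h)=\|\one_{\{x_1>vt+h\}}u\|_{Y^q},\qquad h>0,
$$
takes no value in $(0,\eta_0]$. It tends to zero as $h\to\infty$, since $\Theta(h)\leq\mathcal T(2\sqrt{vh})$. It is also continuous. Indeed, $(vt+h)/\sqrt t\to\infty$ as $t\to0$ and as $t\to\infty$. So, by \eqref{tight}, very small and very large times contribute little, locally uniformly in $h$. On the remaining compact time interval we use dominated convergence.

Hence $\Theta\equiv0$. Since $v$ and $h$ are arbitrary, $u=0$ for $x_1>0$. The same argument applies to $u(t,-x)$, so $u=0$.
\end{proof}

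\section{Global well-posedness and scattering}\label{global}

We first check that a space-time bound implies scattering.

\begin{lemma}\label{scattering}
Let $u\in S(\R)$ be a global solution of \eqref{NLB}. Then $e^{it\omega}\psi(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{lemma}

\begin{proof}
By time reversal, it suffices to show that $\int_0^\infty e^{is\omega}F(u(s))\,ds$ converges in $L^2$. We know that $F(u)\in L^a_{t,x}$. If $m=0$, the classical Strichartz estimate for $e^{it\Delta}$ finishes the proof. Otherwise, we rescale so that $m=1$.

{\bf High frequencies.} For $K\geq1$, Lemma \ref{decay}(i) gives $\|e^{it\omega}P_K\|_{a\to a'}\lesssim|t|^{-2/a'}$. We use $TT^*$, HLS and the Littlewood--Paley inequality, recalling that $a<2$, to get
$$
\Big\|\sum_{K\geq1}P_K^2\int e^{is\omega}g(s)\,ds\Big\|_2^2\lesssim\sum_K\|P_Kg\|_{L^a_{t,x}}^2\lesssim\|g\|_{L^a_{t,x}}^2.
$$
So the high frequency part of the integral converges.

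{\bf Low frequencies.} We first show that $\|u(t)\|_r\to0$ as $t\to\infty$. Suppose that $\|u(T)\|_r\geq\epsilon$. By \eqref{refined}, $\|u_K(T)\|_\infty\gtrsim_\epsilon K^{(N-4)/2}$ for some $K$. Since $\|\partial_tu_K\|_\infty\lesssim K^{N/2}$, this bound persists for a time $\gtrsim_\epsilon K^{-2}$. Bernstein's inequality then gives $\|u\|_{S([T,\infty))}\gtrsim_\epsilon1$, which is impossible for large $T$.

Next, Lemma \ref{decay}(i) gives $\int_\R\|\omega^{-1}e^{it\omega}P_K\|_{r'\to r}\,dt\lesssim1$. By Young's inequality, the Littlewood--Paley inequality and $TT^*$,
\begin{equation}\label{endpoint}
\|G_1g\|_{L^2_tL^r_x}\lesssim\|g\|_{L^2_tL^{r'}_x},\qquad\|\omega^{-1/2}e^{it\omega}\phi\|_{L^2_tL^r_x}\lesssim\|\phi\|_2.
\end{equation}
Since $\omega\geq1$, for $T<T'$ we deduce
$$
\|u\|_{L^2([T,T'];L^r)}\lesssim\|\psi(T)\|_2+\sup_{t\geq T}\|u(t)\|_r^\alpha\,\|u\|_{L^2([T,T'];L^r)}.
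$$
Taking $T$ large, we get $u\in L^2([0,\infty);L^r)$, and hence $F(u)\in L^2([0,\infty);L^{r'})$. By the dual of the second estimate in \eqref{endpoint}, $\int_0^\infty\omega^{-1/2}e^{is\omega}F(u)\,ds$ converges in $L^2$. This takes care of the frequencies $K<1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By Section \ref{local} and Lemma \ref{scattering}, it is enough to prove that $E_c=\infty$. Suppose not, and let $u$ be a critical solution with lifespan $I$.

The sequence $(\lambda_k)$ is unbounded. Otherwise, Proposition \ref{key} would give $\sum_{k\in\mathbb Z}\lambda_k^2<\infty$. Then $\lambda_k\to0$ as $k\to\pm\infty$, and the same proposition would force this sum to vanish. By Proposition \ref{compact}(ii), every critical solution therefore has $m=0$ and an unbounded lifespan.

Suppose that $I=\R$. Then $t_k\to\infty$ as $k\to\infty$, and Proposition \ref{key} gives $t_k-t_0\leq C'\lambda_k^2$ for large $k$. So the solutions $u^k$ in \eqref{uk} satisfy $\|u^k\|_{S([-C',0])}\to\infty$. By Lemma \ref{PS}, a subsequence of their data converges to the data of a critical solution $U$. By Corollary \ref{continuity}, $U$ is not defined on all of $[-C',0]$. In this case we replace $u$ by $U$.

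Thus we may assume that $I$ is a half-line. After a time translation, and a time reversal if needed, $I=(0,\infty)$. Then $\lambda_j\to0$ as $j\to-\infty$. Letting $j\to-\infty$ in Proposition \ref{key}, we find that
$$
t\lesssim\lambda_k^2\lesssim|J_{k-1}|\leq t\qquad\text{for }t\in J_k.
$$
So $\lambda_k\sim\sqrt t$ and $|J_k|\sim t$ on $J_k$. In particular, the endpoints of the $J_k$ grow geometrically, and $\sum_{j\leq k}\lambda_j\lesssim\lambda_k$. Since $|x_{j+1}-x_j|\lesssim\lambda_j$, the points $x_j$ converge as $j\to-\infty$. After a translation in space the limit is $0$, and $|x_k|\lesssim\lambda_k$.

By Proposition \ref{compact}(i), $u$ now satisfies the hypothesis of Theorem \ref{rigidity}. Hence $u=0$, which contradicts $E[u]=E_c>0$.
\end{proof}

\end{document}
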